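\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem*{theoA}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
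\newcommand{\tH}{\widetilde{H}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\ind}{\mathrm{ind}}

\title{Supersingular representations of $\GL_n(F)$ of finite presentation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 11F70, 14G45}

\begin{document}

\begin{abstract}
For every finite extension $F\neq\Qp$ of $\Qp$ and every $n\geq6$, we construct an irreducible admissible supersingular representation of $\GL_n(F)$ over $\overline{\mathbb F}_p$ which is of finite presentation. For $n=2$ no such representation exists, by theorems of Schraen and Wu.
\end{abstract}

\maketitle

Colmez's functor \cite{Co}, which realises the mod $p$ Langlands correspondence for $\GL_2(\Qp)$, is built on representations given by finitely many generators and finitely many relations. By the work of Barthel--Livn\'e \cite{BL} and Breuil \cite{Br}, these include all irreducible representations with a central character. Vign\'eras \cite{Vi} extended the construction to admissible representations of finite presentation of $\GL_2(F)$, for $F$ a finite extension of $\Qp$. When $F\neq\Qp$, however, no supersingular representation of $\GL_2(F)$ is of finite presentation. This was proved by Schraen \cite{Schr} for $F$ quadratic and by Wu \cite{Wu} in general, after Hu \cite{Hu} had treated local fields of characteristic $p$.

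For $\GL_n(F)$ with $n\geq3$, the principal series are of finite presentation \cite{Ol}, and Herzig \cite{He} has classified the irreducible admissible representations in terms of supersingular ones. What is known about the latter resembles the case $n=2$. For instance, certain universal supersingular representations, which are defined by finitely many Hecke relations, are not admissible \cite{FLLMR}. One might expect that finitely many relations never cut out a supersingular representation outside $\GL_2(\Qp)$ and closely related groups, and we know of no earlier example. The purpose of this article is to show that this expectation is false.

\begin{theoA}[Theorem \ref{theo:main}]
Let $F\neq\Qp$ be a finite extension of $\Qp$ and let $n\geq6$. Then $\GL_n(F)$ has an irreducible admissible supersingular representation over $\overline{\mathbb F}_p$ which is of finite presentation.
\end{theoA}

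There is no hypothesis on $p$ or on the ramification of $F$. We do not decide the cases $3\leq n\leq5$, nor the case $F=\Qp$, $n\geq3$.

The construction is local. Let $\tH$ be the universal cover of the Lubin--Tate group of $F$ over $\overline{\mathbb F}_p$. The group $\GL_n(F)$ acts smoothly on the local cohomology
\[
H^n_\m(\cO(\tH^n))=H^n_\m\bigl(\overline{\mathbb F}_p[[x_1^{1/p^\infty},\dots,x_n^{1/p^\infty}]]\bigr),
\]
which is an analogue of the Schwartz space of $F^n$. Imposing a central character gives a representation $\Theta$, as in the theta correspondence for the pair $(\GL_n,\GL_1)$. We show that the kernel $\Theta_1$ of the map from $\Theta$ to its $\SL_n(F)$-coinvariants is nonzero, admissible and of finite length, and that all its irreducible quotients are supersingular and of finite presentation.

Like Schraen, and Emerton \cite{Em} before him, we work over the completed group algebra of a unipotent radical. Ours is $N=\mathrm M_{a\times b}(F)$, with $a+b=n$. The characters of $N$ are matrices of sections of a line bundle on the Fargues--Fontaine curve, and $\Theta_1$ is supported on the matrices of rank one; this is an analogue of Howe's notion of rank \cite{Ho}. The proof of finite presentation has two steps. First, finitely many relations force a representation to be killed by the whole ideal of the rank one locus. The reason is that a $2\times2$ minor is invariant under a copy of $\SL_2(F)$, and this group lets us write each vector in terms of vectors on which the minor is smaller. Nothing like this is available for $n=2$. Second, up to a subspace on which $N$ acts trivially, $\Theta_1$ is a direct summand of a cohomology group of the rank one locus, and this cohomology is computed by Koszul complexes. To prove finite length we restrict to an elliptic torus, an idea used for $\GL_2$ by Zhao \cite{Zh} and by Dotto, Le, Le Hung and Morra \cite{DLLM}, and we apply a theorem of Hu, Morra and Schraen \cite{HMS}.

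The first part of the article is commutative algebra. We study perfect power series rings, construct the ideal of the rank one locus, and prove the two finiteness statements behind the steps above. In the second part we define $\Theta$, prove that it is admissible of finite length, express it as a cohomology group, and prove the theorem.

Throughout, $k=\overline{\mathbb F}_p$, and $F$ is an extension of $\Qp$ of degree $d\geq2$, with uniformiser $\varpi$ and residue field $\mathbb F_q\subset k$. All representations are smooth and $k$-linear. The letter $C$ denotes an algebraically closed field containing $k$, complete for a nontrivial real valuation $v$.

\section{Modules over $k[[N]]$}

\subsection{Generalities}

A \emph{perfect power series ring of dimension $h$} is the $(y_1,\dots,y_h)$-adic completion $A$ of $k[y_1^{1/p^\infty},\dots,y_h^{1/p^\infty}]$. Its maximal ideal $\m_A$ satisfies $\m_A^2=\m_A$. We write $(y^t)=(y_1^t,\dots,y_h^t)$. For an ideal $\fc$ and $s\in p^\Z$, we write $\fc^{[s]}$ for the image of $\fc$ under $f\mapsto f^s$.

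The local cohomology $S(A)=H^h_{(y)}(A)$ has as a basis the monomials $y^{-\alpha}$ with $\alpha\in\Z[1/p]_{>0}^h$. For $t\in(0,\infty]$, let $S(A)_{<t}$ be the span of those with $|\alpha|=\sum\alpha_i<t$.

The \emph{link} $\Lk(A)$ is the compact space of valuations $v:A\to[0,\infty]$ with $\min_iv(y_i)=1$. Every continuous $k$-homomorphism $A\to\cO_C$ which is nonzero on $\m_A$ defines, after rescaling, a point of $\Lk(A)$. In particular, continuous automorphisms of $A$ act on $\Lk(A)$. We write $k(v)$ for the completed residue field at $v$ and $k(v)^{\circ\circ}$ for the maximal ideal of its valuation ring. Let $\delta(v)$ be the transcendence degree over $k$ of the residue field of that valuation ring. Abhyankar's inequality gives $\delta(v)\leq h-1$. For an ideal $\fc$ we put $v(\fc)=\inf_{f\in\fc}v(f)$.

\begin{lemm}\label{lemm:BS}
Let $\fc\subset A$ be a finitely generated open ideal and $f\in A$. If $v(f)\geq h\,v(\fc)$ for all $v\in\Lk(A)$, then $f\in\fc$.
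\end{lemm}

\begin{proof}
Choose $l$ with $(y)^l\subset\fc$. Truncating the generators of $\fc$ modulo $(y)^l$, and $f$ modulo $(y)^{hl}$, we may assume that $\fc$ and $f$ come from a regular local ring $A_0=k[[y_1^{1/p^j},\dots,y_h^{1/p^j}]]$. Every discrete valuation centred at the maximal ideal of $A_0$ extends to $A$. Hence $f$ is integral over $\fc^h$ in $A_0$. By the Brian\c con--Skoda theorem \cite{LS}, the integral closure of $\fc^h$ in a regular local ring of dimension $h$ is contained in $\fc$.
\end{proof}

\subsection{Cohomology of links}

The analytic locus $A^{an}$ of $\mathrm{Spa}(A,A)$ is a perfectoid space whose underlying space is spectral, and $\Lk(A)$ is its maximal Hausdorff quotient. The fibre over $v$ is the space of valuation rings over $k$ of the residue field of $k(v)$. It is irreducible, so a sheaf on a closed subset of $\Lk(A)$ has the same cohomology as its pullback to $A^{an}$.

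Let $\cO^{\circ\circ}$ be the sheaf of topologically nilpotent functions on $A^{an}$. The sheaf $\cO/\cO^{\circ\circ}$ is the pullback of a sheaf $\cF$ on $\Lk(A)$, with stalks $k(v)/k(v)^{\circ\circ}$. For $t\in(0,\infty]$, let $\cF_t\subset\cF$ be the subsheaf of sections of valuation $>-t$, so that $\cF_\infty=\cF$.

\begin{lemm}\label{lemm:cd}
Let $Z\subset\Lk(A)$ be closed, with $\delta\leq\delta_0$ on $Z$. Then every sheaf on $Z$ has vanishing cohomology in degrees $>\delta_0$.
\end{lemm}

\begin{proof}
The preimage of $Z$ in $A^{an}$ is a spectral space of Krull dimension at most $\delta_0$. The cohomological dimension of a spectral space is at most its Krull dimension \cite{Sche}.
\end{proof}

\begin{lemm}\label{lemm:cech}
Let $h\geq2$. Then $H^j(\Lk(A),\cF_t)$ is $k$ for $j=0$, is $S(A)_{<t}$ for $j=h-1$, and is zero otherwise. For $t=\infty$ these identifications commute with continuous automorphisms of $A$.
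\end{lemm}

\begin{proof}
Cover $A^{an}$ by the affinoids $\{|y_j|\leq|y_i|\text{ for all }j\}$, $1\leq i\leq h$. On an affinoid perfectoid space, $\cO$ is acyclic and $\cO^+$ is almost acyclic \cite[Thm.~6.3]{Scho}. So $\cO^{\circ\circ}$ and $\cF_t$ are acyclic there, and we may use the \v Cech complex. On the intersection indexed by $J\subset\{1,\dots,h\}$, the sections of $\cF_t$ have as a basis the $y^\alpha$ with $\alpha_i\geq0$ for $i\notin J$ and $-t<|\alpha|\leq0$. As for projective space, a monomial contributes only if all its exponents are nonnegative, so that $\alpha=0$, or all are negative. The identification in degree $h-1$ is induced by the map from the cohomology of the punctured spectrum of $A$, so it is equivariant.
\end{proof}

\subsection{Matrices of rank one}\label{sec:rank}

Let $a,b\geq1$, $N=\mathrm M_{a\times b}(F)$ and $D=abd$. Let $R=k[[N]]$ be the inverse limit of the algebras $k[N/N_0]$ over the compact open subgroups $N_0$. Smooth representations of $N$ are the same as discrete $R$-modules. The group $L=\GL_a(F)\times\GL_b(F)$ acts on $N$, and we put $P=L\ltimes N$. The central element $z=(p,1)$ of $L$ acts on $N$ by multiplication by $p$.

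Let $u_1,\dots,u_D$ be a $\Zp$-basis of the lattice dual to $\mathrm M_{a\times b}(\cO_F)$ for the pairing $\mathrm{Tr}_{F/\Qp}\sum u_{ij}w_{ij}$. Define $X_i\in R$ by $\mathrm{AH}(X_i)=u_i$, where $\mathrm{AH}$ is the Artin--Hasse exponential. Then $R$ is a perfect power series ring in $X_1,\dots,X_D$, and $z(X_i)=X_i^p$. We write $\m=\m_R$.

Let $B^+$ be the completion of $W(\cO_C)[1/p]$ for the Gauss valuations
\[
v_\rho\Bigl(\sum p^i[c_i]\Bigr)=\inf_i\,(v(c_i)+i\rho),\qquad\rho>0.
\]
By \cite[Ch.~4]{FF}, the map $\log[\,\cdot\,]$ is an isomorphism from $1+\m_C$ onto $(B^+)^{\varphi=p}$, and
\[
\log[\mathrm{AH}(x)]=\ell(x):=\sum_{i\in\Z}p^i[x^{p^{-i}}].
\]
A $C$-point $\zeta$ of $R$ is a continuous character $N\to1+\m_C$. We identify it with the matrix $(\zeta_{ij})$ with entries in $F\otimes_{\Qp}(B^+)^{\varphi=p}$ such that $\log[\zeta(u)]=\mathrm{Tr}_{F/\Qp}\sum u_{ij}\zeta_{ij}$.

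Assume $a,b\geq2$ for the rest of this part. Let $\cY\subset\Lk(R)$ be the locus where all $2\times2$ minors of $\zeta$ vanish, and put
\[
I=\{f\in R: v(f)=\infty\text{ for all }v\in\cY\},\qquad\Rb=R/I.
\]

The minors are not elements of $R$, but we can measure their size. For nonzero $c\in\m_C$, the ring $W_c=W(\cO_C)/[c]$ is $p$-adically complete and has no $p$-torsion. The map $W(\cO_C)[1/p]\to W_c[1/p]$ is continuous for each $v_\rho$, so it extends to $B^+$. For a minor $\Delta$, put
\[
\nu_\Delta(\zeta)=\sup\{v(c):\text{the image of }\Delta(\zeta)\text{ in }F\otimes_{\Zp}W_c\text{ lies in }\cO_F\otimes_{\Zp}W_c\}.
\]
This number depends only on $\pm\Delta(\zeta)$. Since $\Delta(p\zeta)=p^2\Delta(\zeta)=\varphi(\Delta(\zeta))$, we have $\nu_\Delta(p\zeta)=p\,\nu_\Delta(\zeta)$. The next lemma shows that $\nu_\Delta$ defines a function on $\Lk(R)$.

\begin{lemm}\label{lemm:nu}
For each $l\geq0$ there is a finitely generated open ideal $\fc_{\Delta,l}\subset R$ such that $v(\fc_{\Delta,l})=\min(\nu_\Delta(v),p^{l+1})$ for all $v\in\Lk(R)$. We have $\nu_\Delta\geq p$, and $\nu_\Delta(\zeta)=\infty$ if and only if $\Delta(\zeta)=0$.
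\end{lemm}

\begin{proof}
The coordinates of $\Delta$ in a $\Zp$-basis of $\cO_F$ have the form $Q(\ell(X_1),\dots,\ell(X_D))$, for quadratic forms $Q$ over $\Zp$. Put $\ell_l(X)=\sum_{i\geq-l}p^{i+l}[X^{p^{-i}}]\in W(R)$ and write
\[
Q(\ell_l(X_1),\dots,\ell_l(X_D))=\sum_{i\geq0}p^i[w_{Q,i}].
\]
Let $\fc_{\Delta,l}$ be generated by $(X^{p^{l+1}})$ and the $w_{Q,i}$ with $i<2l$. Suppose $\zeta$ is normalised and $v(c)\leq p^{l+1}$. Then $p^l\ell(X_j)=\ell_l(X_j)$ in $W_c[1/p]$. So $\Delta(\zeta)$ is integral there exactly when $v(w_{Q,i})\geq v(c)$ for all $Q$ and all $i<2l$. This proves the formula, and the case $l=0$ gives $\nu_\Delta\geq p$.

If $\Delta(\zeta)=0$ then $\nu_\Delta(\zeta)=\infty$. Conversely, suppose $\nu_\Delta(\zeta)=\infty$, and let $\beta$ be a coordinate of $\Delta(\zeta)$. It is the limit of the elements $p^{-2l}\sum_ip^i[w_{Q,i}(\zeta)]$, whose Gauss valuation is at least $\min(0,p^{l+1}-2l\rho)$. Hence $v_\rho(\beta)\geq0$ for all $\rho$. But $\varphi(\beta)=p^2\beta$ gives $v_{p\rho}(\beta)/(p\rho)=v_\rho(\beta)/\rho-2$. So $\beta=0$.
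\end{proof}

Put $\nu=\min_\Delta\nu_\Delta$ and $\fc_l=\sum_\Delta\fc_{\Delta,l}$. Then $v(\fc_l)=\min(\nu(v),p^{l+1})$, and $\cY=\{\nu=\infty\}$ is closed.

\begin{prop}\label{prop:closed}
If $v_0\in\Lk(R)\setminus\cY$, then $v_0(I)<\infty$. In particular $I\neq0$.
\end{prop}

\begin{proof}
Fix $e\geq1$ with $p^e\geq D$, and $l$ with $p^{l+1-e}>\nu(v_0)$. Choose $f_0\in\fc_l$ with $v_0(f_0)=\nu(v_0)$. Put $s_i=p^{-ie}$ and $t_i=p^{l+1+(i-1)e}$. If $f_i\in\fc_{l+2ie}^{[s_i]}$, then $v(f_i)\geq p^e\min(s_{i+1}\nu(v),t_i)$ for all $v$. By Lemma \ref{lemm:BS} there is $f_{i+1}\in\fc_{l+2(i+1)e}^{[s_{i+1}]}$ with $f_{i+1}-f_i\in(X^{t_i})$. The sequence $(f_i)$ converges to some $f\in R$. On $\cY$ we have $v(f_i)\geq p^{l+1+ie}$, so $f\in I$. Finally $v_0(f-f_0)\geq t_0>v_0(f_0)$, so $v_0(f)$ is finite.
\end{proof}

\begin{defi}
Let $s>0$. A vector of a smooth representation of $P$ is \emph{$(\Delta,s)$-small} if, for some $t<\infty$, it is killed by the ideal
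\[
I_\Delta(s,t)=\{f\in R: v(f)\geq\min(s\,\nu_\Delta(v),t)\text{ for all }v\in\Lk(R)\}.
\]
\end{defi}

The $(\Delta,s)$-small vectors form an $R$-submodule. Every vector is $(\Delta,s)$-small for some $s$, by Lemma \ref{lemm:BS} and the bound $\nu_\Delta\geq p$. An element of $L$ changes the normalisation of valuations by a bounded factor, which only affects $t$. So if $g\in L$ transforms $\Delta$ into $\pm\Delta'$, it takes $(\Delta,s)$-small vectors to $(\Delta',s)$-small vectors. Finally, as $\nu_\Delta(p\zeta)=p\,\nu_\Delta(\zeta)$, the element $z^{\pm1}$ takes $(\Delta,s)$-small vectors to $(\Delta,p^{\pm1}s)$-small vectors.

\begin{prop}\label{prop:propag}
Let $\Pi$ be a smooth representation of $P$ and $V\subset\Pi$ a finite-dimensional subspace with $\Pi=R[z^{\pm1}]V$. Let $J\subset L$ be a subgroup fixing a minor $\Delta$. If $V\subset R\cdot k[J]\,z^{-1}V$, then $I\Pi=0$.
\end{prop}

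\begin{proof}
All vectors of $V$ are $(\Delta,s)$-small for some $s$. The hypothesis shows that they are then $(\Delta,s/p)$-small. By iteration, $V$ and hence $\Pi$ consist of vectors which are $(\Delta,s)$-small for every $s>0$. Applying permutation matrices, we get the same for every minor.

Let $f\in I$, and let $w\in\Pi$ be killed by $(X^t)$. The compact set $\{v:v(f)\leq Dt\}$ does not meet $\cY$, so $\nu$ is bounded on it. Also $f\in\m$, so $v(f)$ has a positive lower bound on $\Lk(R)$. Hence there is $s\in p^\Z$ with $v(f)\geq D\min(s\nu(v),t)$ for all $v$. By Lemma \ref{lemm:BS}, $f\in\fc_l^{[s]}+(X^t)$ for every $l$. But $\fc_{\Delta,l}^{[s]}\subset I_\Delta(s,sp^{l+1})$ kills $w$ when $l$ is large. So $fw=0$.
\end{proof}

\subsection{A lifting property}

The restriction of $\cF_t$ to $\cY$ is a sheaf of $\Rb$-modules. We write $\Rb[z^{\pm1}]$ for the twisted Laurent polynomial ring.

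\begin{prop}\label{prop:lift}
Let $M$ be an $\Rb[z^{\pm1}]$-module and $j\geq1$. Let $\psi:R\Gamma(\cY,\cF)\to M[-j]$ be a morphism in the derived category of $\Rb$-modules which commutes with $z$.
\begin{enumerate}
\item For $t<\infty$, the image of $H^j(\cY,\cF_t)$ in $M$ lies in a finitely generated $R$-submodule.
\item If $M$ is a filtered colimit of $\Rb[z^{\pm1}]$-modules $M_i$, then $H^j(\psi)$ lifts to an $\Rb[z^{\pm1}]$-linear map $H^j(\cY,\cF)\to M_i$ for some $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Two perfect algebras over a perfect ring are Tor-independent \cite[Lemma 3.16]{BS}. In particular $\Rb\otimes^{\mathbf L}_R\Rb=\Rb$, so the functor $\Rb\otimes_R^{\mathbf L}-$ does not change the stalks of $\cF_t$ on $\cY$.

Let $v\notin\cY$ and let $\cO_v$ be the valuation ring of $k(v)$. The ideal $I\cO_v$ is proper and radical, and it is nonzero by Proposition \ref{prop:closed}. So $\Rb\otimes^{\mathbf L}_R\cO_v$ is the residue field of $\cO_v$. The stalk of $\cF_t$ at $v$ is the quotient of two flat $\cO_v$-modules, each equal to its product with $k(v)^{\circ\circ}$. Thus $\Rb\otimes^{\mathbf L}_R-$ kills this stalk. Since $\Lk(R)$ is compact of finite cohomological dimension, the projection formula gives
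\[
R\Gamma(\cY,\cF_t)=\Rb\otimes_R^{\mathbf L}R\Gamma(\Lk(R),\cF_t).
\]

Put $c=D-1-j$. By Lemma \ref{lemm:cech} and the equality $\Rb\otimes^{\mathbf L}_Rk=k$, we obtain $H^j(\cY,\cF_t)=\Tor_c^R(\Rb,S(R)_{<t})$. Moreover $\psi$ factors uniquely through $\Rb\otimes^{\mathbf L}_RS(R)[1-D]$. So $\psi$ corresponds to a $z$-invariant class $\kappa\in\Ext^c_R(S(R),M)$, and $H^j(\psi)$ is the map $\Tor_c^R(\Rb,S(R))\to M$ induced by $\kappa$.

Let $Q_l\subset S(R)$ be the submodule killed by $(X^{p^l})$. Then $Q_l\simeq R/(X^{p^l})$ has a finite free Koszul resolution, $zQ_l=Q_{l+1}$, and $S(R)=\bigcup Q_l$. The restriction of $\kappa$ to $Q_l$ is represented by a map from a finite free module to $M$, and the image of this map contains that of $\Tor_c^R(\Rb,Q_l)$. As $S(R)_{<t}\subset Q_l$ for large $l$, this proves (1).

The functor $\Ext^c_R(Q_0,-)$ commutes with filtered colimits. So for large $i$, the restriction of $\kappa$ to $Q_0$ lifts to a class $\kappa'\in\Ext_R^c(Q_0,M_i)$ such that $z\kappa'\in\Ext_R^c(Q_1,M_i)$ restricts to $\kappa'$. The classes $z^l\kappa'$ induce compatible maps $\Tor^R_c(\Rb,Q_l)\to M_i$. Their colimit commutes with $z$ and lifts $H^j(\psi)$.
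\end{proof}

\section{Applications to representations of $\GL_n(F)$}

Let $G=\GL_n(F)$ and $K=\GL_n(\cO_F)$, and let $Z$ be the centre of $G$. For $n=a+b$ we identify $P$ with the standard upper parabolic subgroup of type $(a,b)$. The root subgroups of $G$ are denoted $U_{ij}$.

\subsection{Representations of finite presentation}

\begin{defi}
A representation $\pi$ of $G$ with a central character is \emph{of finite presentation} if there are a finite-dimensional representation $V$ of $KZ$ and a surjection $\ind_{KZ}^GV\to\pi$ whose kernel is a finitely generated $k[G]$-module.
\end{defi}

In that case $\mathrm{Hom}_G(\pi,-)$ commutes with filtered colimits, so every surjection from a finitely generated representation onto $\pi$ has a finitely generated kernel. For irreducible $\pi$ one may therefore take $V$ irreducible, as in \cite{Schr}.

\begin{lemm}\label{lemm:kernel}
Let $\Pi$ be a finitely generated representation of $G$ with a central character. Let $W\subset\Pi$ be a subrepresentation on which $\SL_n(F)$ acts trivially, such that $\Pi/W$ is admissible. Then $W$ is finite-dimensional.
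\end{lemm}

\begin{proof}
The group $\SL_n(F)$ is generated by two maximal parahoric subgroups $K_1,K_2$. Because of the central character, the dual $M=(\Pi/W)^\vee$ is finitely generated over the Iwasawa algebra of every compact open subgroup of $\SL_n(F)$. By Lazard's noetherianity and duality theorems \cite{La}, the spaces $H^1(K_i,M)$ and $H^0(K_1\cap K_2,M)$ are finite-dimensional.

So every $\lambda$ in a subspace of finite codimension of $W^\vee$ extends to a $K_i$-invariant linear form $\lambda_i$ on $\Pi$, for $i=1,2$. We choose $\lambda_i$ to depend linearly on $\lambda$. Then $\lambda_1-\lambda_2\in H^0(K_1\cap K_2,M)$ vanishes on a further subspace of finite codimension, and there $\lambda_1$ is $\SL_n(F)$-invariant. The invariant linear forms on $\Pi$ form a finite-dimensional space, because $Z\,\SL_n(F)$ has finite index in $G$.
\end{proof}

\subsection{The representation $\Theta$}

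For $0<e<d$, fix a $p$-divisible group $H_e$ over $k$ of height $d$ and dimension $e$, with an action of $\cO_F$. For $H=H_1$ we take the Lubin--Tate group, with a coordinate $x$ in which $[\varpi](x)=x^q$ and Teichm\"uller representatives act linearly. The universal covers $\tH_e$ and $\tH_e^\vee$ of $H_e$ and of its Cartier dual are the formal spectra of perfect power series rings of dimensions $e$ and $d-e$ \cite[Prop.~3.1.3]{SW}. Cartier duality gives a pairing $\langle\xi,x\rangle$ between them, with values in $\widehat{\mathbb G}_m$.

Let $\cX$ be the Fargues--Fontaine curve of $C$ and $F$. We use the following facts.
\begin{itemize}
\item[(C1)] The scheme $\cX$ is integral and regular of dimension one, with $\mathrm{Pic}(\cX)=\Z$ and $H^0(\cO)=F$. For $e\geq1$, every nonzero section of $\cO(e)$ is a product of $e$ sections of $\cO(1)$, each with exactly one zero. For $E/F$ finite, $\cX\otimes_FE$ is the curve of $C$ and $E$. See \cite[Ch.~6]{FF}.
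\item[(C2)] Functorially in $C$, we have $\tH_e(\cO_C)=H^0(\cO(e))$ and $\tH_e^\vee(\cO_C)=H^0(\cO(d-e))$. Moreover $\log[\langle\xi,x\rangle]=\mathrm{Tr}_{F/\Qp}(x\xi)$, where $x\xi\in H^0(\cO(d))=F\otimes_{\Qp}(B^+)^{\varphi=p}$.
\end{itemize}
The second fact follows from the full faithfulness of the Dieudonn\'e functor up to isogeny over $\cO_C/c$ \cite[Thm.~A]{SW}. Indeed, $x$ and $\xi$ are $\cO_F$-linear homomorphisms $F/\cO_F\to H_e$ and $H_e\to\mu_{p^\infty}\otimes\cO_F$ up to isogeny, and the pairing is the trace of their composite.

\subsubsection{}
The group $G$ acts on the right on $\tH^n$, hence on the left on $\cS^n=S(\cO(\tH^n))=(\cS^1)^{\otimes n}$. The central element $\varpi$ sends $x^{-\alpha}$ to $x^{-q\alpha}$.

Let $\Lambda_i=\varpi^{-i}(T_pH)^n$, a subgroup scheme of $\tH^n$. Put
\[
A_i=\cO(\tH^n/\Lambda_i)=k[[x_1^{q^i},\dots,x_n^{q^i}]],\qquad A'_j=\cO\bigl((\tH^\vee)^n/\Lambda_{-j}^\perp\bigr).
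\]
Both are ordinary power series rings. Let $\fa_i$ and $\fb_j$ denote their maximal ideals, and also the ideals that these generate in larger rings. For $i+j\geq0$, the group algebra of the finite group scheme $\Lambda_i/\Lambda_{-j}$ is $A'_{-i}/\fb_j$. With $e_i=(x_1\cdots x_n)^{-q^i}$, put
\[
\cS[i,j]=\cO(\Lambda_i/\Lambda_{-j})\,e_i=\bigl\langle x^{-\alpha}:\alpha\in(q^{-j}\Z)^n,\ 0<\alpha_h\leq q^i\text{ for all }h\bigr\rangle .
\]
These spaces exhaust $\cS^n$. An automorphism of $\tH^n$ preserving $\Lambda_i$ acts on $e_i$ through its determinant on the tangent space of $\tH^n/\Lambda_i$. Hence a congruence subgroup fixes $\cS[i,j]$, and $\cS^n$ is smooth.

The group scheme $\Lambda_i$ acts on $\cS[i,j]$ by translation of functions, fixing $e_i$. These actions are compatible, and they make $\cS^n$ a discrete $\cO((\tH^\vee)^n)$-module. The submodule killed by $\fb_j$ is $\bigcup_i\cS[i,j]$. The actions of $A_i$ and $A'_j$ commute when $i+j\geq0$.

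\begin{lemm}\label{lemm:fourier}
There is an isomorphism of $\cO(\tH^\vee)$-modules $\cS^1\simeq S(\cO(\tH^\vee))$ which commutes with $F^\times$ up to a character. Here $\gamma\in F^\times$ acts on $\tH^\vee$ by $\gamma^{-1}$.
\end{lemm}

\begin{proof}
The group algebra of $\Lambda_i/\Lambda_{-j}$ is a local Frobenius algebra. Its socle is spanned by the invariant integral, which is nonzero on the socle of $\cO(\Lambda_i/\Lambda_{-j})$ \cite{LaSw}. So the latter socle, which corresponds to $ke_{-j}$, generates $\cS[i,j]$ under translation. Therefore the $\fb_j$-torsion of $\cS^1$ is free over $\cO(\tH^\vee)/\fb_j$ with basis $e_{-j}$. As $e_{-j}$ spans the translation invariants of $\cS[-j,j+1]$, we have $e_{-j}=\delta_je_{-j-1}$, where $\delta_j$ spans the socle of $A'_j/\fb_{j+1}$.

Let $e'_j$ span the socle of the top local cohomology of $A'_j$. By flat base change, the $\fb_j$-torsion of $S(\cO(\tH^\vee))$ is free over $\cO(\tH^\vee)/\fb_j$ with basis $e'_j$. Again $e'_j=\delta'_je'_{j+1}$, where $\delta'_j$ spans the socle of $A'_j/\fb_{j+1}$. After rescaling the $e'_j$, the maps $e_{-j}\mapsto e'_j$ therefore glue to an isomorphism. Up to a scalar it is the only one that sends each line $ke_{-j}$ to $ke'_j$. The group $F^\times$ permutes the two families of lines in the same way, which gives the equivariance.
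\end{proof}

\subsubsection{}
Let $n=a+b$ with $a,b\geq1$, and put
\[
R'=\cO\bigl(\tH^a\times(\tH^\vee)^b\bigr),\qquad r=a+b(d-1),\qquad S=S(R').
\]
The ring $R'$ has dimension $r$. Applying Lemma \ref{lemm:fourier} to the last $b$ factors, we identify $\cS^n$ with $S$. Then $\GL_a(F)$, which contains $z$, acts naturally on $S$, and the diagonal torus acts naturally up to a character.

An element $u\in N$ acts on $\tH^a\times\tH^b$ by $(x,x')\mapsto(x,x'+xu)$. This is translation of $x'$ by the point $xu$, so $u$ acts on $S$ by multiplication by $\langle\xi,xu\rangle\in R'$. Thus $R$ acts on $S$ through a continuous homomorphism $\mu:R\to R'$. By (C2), $\mu$ sends a point $(x,\xi)$ to the matrix $\zeta_{ij}=x_i\xi_j$.

From now on we let $\Gamma=F^\times$ act on $S$ through its action $(x,\xi)\mapsto(\gamma x,\gamma^{-1}\xi)$ on $R'$. This is the action of $Z$ twisted by a character. We define
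\[
\Theta=S^{\cO_F^\times}/(\varpi-1)S^{\cO_F^\times}.
\]
It is a representation of $G$ with a central character. As $\varpi-1$ is injective on $S$, it embeds in $S/(\varpi-1)S$.

\begin{lemm}\label{lemm:gap}
For every $t>0$, the subspace $\cS^2_{<t}$ generates $\cS^2$ under $\SL_2(F)$.
\end{lemm}

\begin{proof}
Choose $\lambda$ with $2q/(q+1)<\lambda<\sqrt q$. Given $t$, choose $\varepsilon\in\Z[1/p]$ with $(q+1)\varepsilon\geq t$ and $t+(q-1)\varepsilon\leq\lambda t$. Let $W\subset\cS^2_{<t}$ be spanned by the $x^{-\alpha}$ with $|\alpha|<t$ and $\alpha_1\leq\varepsilon$. Choose $g_0,\dots,g_q\in\SL_2(\cO_F)$ such that the linear terms $\ell_i$ of the $g_i(x_1)$ are pairwise non-proportional.

We claim that $\cS^2_{<t}=\sum_ig_iW$. We may work in the top local cohomology of $k[[x_1^{1/p^j},x_2^{1/p^j}]]$, with $p^j\varepsilon\in\Z$, and pass to the graded pieces for the pole order. The piece of pole order $\tau<t$ is dual to the space of forms of degree $\tau-2/p^j$. The image of $g_iW$ in it is the orthogonal of the multiples of $\ell_i^\varepsilon$. No nonzero form of degree $<t$ is divisible by $\prod_i\ell_i^\varepsilon$, and the claim follows.

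The matrix $\mathrm{diag}(\varpi,1)$ sends $W$ into $\cS^2_{<\lambda t}$. Using this twice, we see that $\cS^2_{<t}$ lies in the span of the translates of $\cS^2_{<\lambda^2t}=\varpi\,\cS^2_{<\lambda^2t/q}$ by matrices of determinant $\varpi^{-2}$. So $\cS^2_{<t}\subset k[\SL_2(F)]\,\cS^2_{<\lambda^2t/q}$. Since $\lambda^2<q$, the lemma follows by iteration.
\end{proof}

\subsection{Admissibility and finite length}

Let $E/F$ be unramified of degree $n$. Identify $\cO_F^n$ with $\cO_E$, so that $E^\times\subset G$, and put $T=1+p^2\cO_E$.

\begin{prop}\label{prop:adm}
The $T$-invariants of $S/(\varpi-1)S$ are finite-dimensional. In particular $\Theta$ is admissible.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\mathcal C=\cO(\tH^n\times(\tH^\vee)^n)$, and put $[\eta]=\langle\xi,x\eta\rangle\in\mathcal C$ for $\eta\in E$. Let $\mathfrak d_u$ be the ideal generated by the $[\eta]-1$, for $\eta$ in a $\Zp$-basis of $p^{-u}\cO_E$. We have $\mathfrak d_u=\mathfrak d_0^{[p^{-u}]}$. A $C$-point $(x,\xi)$ is a pair of sections of line bundles on the integral scheme $\cX\otimes_FE$. If it kills $\mathfrak d_0$, their product is zero by (C2), so $x=0$ or $\xi=0$.

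Choose $c\geq1$ with $\fa_{-1}\subset\fa_{-c}^2$ and $\fb_{-1}\subset\fb_{-c}^2$. By the above, $v(\mathfrak d_0)$ is finite wherever $v(\fa_{-c}\fb_{-c})$ is. So it is bounded on any compact set $\{v(\fa_{-c}\fb_{-c})\leq\text{constant}\}$. By Lemma \ref{lemm:BS}, for $u$ large we get $\fa_{-c}\fb_{-c}\subset\mathfrak d_u+\fa_c+\fb_c$. Hence
\begin{equation}\label{eq:null}
\fa_{-1}\fb_{-1}\subset\fa_{-c}\fb_{-c}\,\mathfrak d_u+\fa_c+\fb_c.
\end{equation}
This amounts to finitely many identities, which already hold in $(A_{-c'}\otimes A'_{-c'})/(\fa_c,\fb_c)$ for some $c'$. We enlarge $c'$ so that $\varpi^{c'-c}p^{-u}\in\cO_F$.

\emph{Step 2.} Let $l=i+j$ be large. The substitution $(x,\xi)\mapsto(\varpi^ix,\varpi^j\xi)$ shifts the indices of $\fa$ by $i$ and those of $\fb$ by $j$, and it sends $[\eta]$ to $[\varpi^l\eta]$. For $l\geq2c'$, the commutative algebra $(A_{i-c'}\otimes A'_{j-c'})/(\fa_{i+c},\fb_{j+c})$ acts on $\cS[i+c,j+c]$.

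An element $\eta\in\varpi^lp^{-u}\cO_E$ induces a homomorphism $\Lambda_{i+c}/\Lambda_{i-c'}\to\Lambda_{c'-j}/\Lambda_{-j-c}$. So $[\eta]$ belongs to this algebra, and it acts by translating $x$ by $x\eta$. That is the action of $1+\eta$, which lies in $T$ for large $l$. By \eqref{eq:null}, for $f\in\fa_{i-1}$ and $f'\in\fb_{j-1}$ we obtain an equality of operators on $\cS[i+c,j+c]$:
\begin{equation}\label{eq:ops}
ff'=\sum_hc_h(\tau_h-1),\qquad\tau_h\in T,\quad c_h\in\fa_{i-c}\fb_{j-c}.
\end{equation}

\emph{Step 3.} The operator $\varpi\in\Gamma$ sends $x^{-\alpha}$ to a nonzero multiple of $x^{-q\alpha}$. So the image $\overline S_l$ of $\cS[i,j]$ in $S/(\varpi-1)S$ depends only on $l$, and the kernel of $\cS[i,j]\to\overline S_l$ is $(\varpi-1)\cS[i-1,j]$.

Let $s\in\cS[i,j]$ have $T$-invariant image. Write $(\tau_h-1)s=(\varpi-1)y_h$ with $y_h\in\cS[i-1,j]$, and put $w=\sum_{|m|\leq c}\varpi^ms$. For $m\neq0$, the vector $\varpi^ms\in\cS[i+m,j-m]$ is killed by $f$ or by $f'$. By \eqref{eq:ops},
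\[
ff's=ff'w=\sum_hc_h(\varpi^{c+1}y_h-\varpi^{-c}y_h)=0,
\]
because $\fb_{j-c}$ kills $\varpi^{c+1}y_h$ and $\fa_{i-c}$ kills $\varpi^{-c}y_h$. Thus $fs\in\cS[i,j-1]$ for each $f=x_h^{q^{i-1}}$. So every monomial of $s$ lies in $\cS[i-1,j]$ or in $\cS[i,j-1]$, and the image of $s$ lies in $\overline S_{l-1}$. By descending induction, all $T$-invariants lie in one finite-dimensional space $\overline S_{l_0}$.

The same argument applies with $T$ replaced by any open subgroup of $T$. This gives admissibility.
\end{proof}

\begin{prop}\label{prop:length}
The representation $\Theta$ has finite length.
\end{prop}

\begin{proof}
The group $T$ acts on $\Theta$ through $\overline T=T/(T\cap Z)\simeq\Zp^{(n-1)d}$. By Proposition \ref{prop:adm}, $\Theta^\vee$ is finitely generated over the noetherian domain $k[[\overline T]]$. We claim that $\SL_n(F)$ acts trivially on any subquotient $\pi$ of $\Theta$ whose dual has rank zero.

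Let $\eta_h\in p^2\cO_E$ lift a basis of $p^2\cO_E/p^2\cO_F$. There is a nonzero power series $f$ such that $f\bigl((\exp\eta_h-1)_h\bigr)$ kills $\pi$. Raise it to the power $p^j$ and conjugate by $g_j=\mathrm{diag}(p^{-j},\dots,p^{-j},1)$. We find that
\[
f^{(j)}\bigl((\exp(p^jg_j\eta_hg_j^{-1})-1)_h\bigr)
\]
kills $\pi$, where $f^{(j)}$ is obtained by raising the coefficients of $f$ to the power $p^j$.

Let $j$ tend to infinity through factorials. Then $f^{(j)}\to f$ coefficientwise. Also $\exp(p^jg_j\eta_hg_j^{-1})$ tends to the element $u_h$ of the unipotent radical $N'\simeq F^{n-1}$ of type $(n-1,1)$ given by the upper right block of $\eta_h$. By smoothness, $f((u_h-1)_h)$ kills $\pi$. The $u_h$ form a $\Qp$-basis of $N'$, since an element of $E$ which stabilises a line lies in $F$.

Identify $N'$ with an extension $E'/F$ of degree $n-1$, in such a way that the $u_h$ lie in $\cO_{E'}$. The annihilator of $\pi$ in $k[[\cO_{E'}]]$ is nonzero and stable under $\cO_{E'}^\times\subset\GL_{n-1}(F)$. By \cite[Th\'eor\`eme 1.1]{HMS}, such an ideal is open. So a nontrivial transvection acts trivially on $\pi$, and hence so does $\SL_n(F)$. This proves the claim.

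An admissible representation with a central character on which $\SL_n(F)$ acts trivially is finite-dimensional. Let $(\pi_i)$ be an increasing sequence of subrepresentations of $\Theta$. The ranks of their duals are constant from some $i_0$ on. By the claim, $\SL_n(F)$ acts trivially on $(\bigcup\pi_i)/\pi_{i_0}$, so the sequence is stationary. Decreasing sequences are stationary because $\Theta^\vee$ is noetherian.
\end{proof}

\subsection{Localisation on the rank one locus}

Let $\Omega\subset\Lk(R')$ be the open set where $x\neq0$ and $\xi\neq0$. By (C1) and (C2), it is exactly the locus where $\mu(\m)$ does not vanish. So $\mu$ induces a $\Gamma$-invariant map $f:\Omega\to\Lk(R)$. The function $\log(v(x)/v(\xi))$ is proper on $\Omega$, and $\varpi$ increases it by an amount lying between two positive constants. Hence $\varpi^\Z$ acts freely and properly on $\Omega$, with compact quotient. In particular $Y=f(\Omega)$ is closed. If $a,b\geq2$, it is contained in $\cY$.

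By (C1), a matrix $\zeta$ of rank one can be written as $\zeta_{ij}=h\,x^0_i\xi^0_j$, where the $x_i^0\in H^0(\cO(e_1))$ have no common zero, the $\xi_j^0\in H^0(\cO(e_2))$ have no common zero, and $h\in H^0(\cO(d-e_1-e_2))$. The three factors are unique up to $F^\times$. Let $Y^\circ\subset Y$ be the locus where $(e_1,e_2)=(1,d-1)$.

\begin{lemm}\label{lemm:geom}
\begin{enumerate}
\item The set $\Phi(\zeta)$ of $C$-points $(x,\xi)$ of $\Omega$ above $\zeta$ is a finite union of free $\Gamma$-orbits, and it does not change when $C$ is enlarged. Over $Y^\circ$ it is a single orbit.
\item If $a,b\geq2$, then $Y^\circ$ is open in $\cY$.
\item We have $\delta\leq r-1$ on $Y$, and $\delta\leq r-\min(a,b)$ on $Y\setminus Y^\circ$. On the part of $Y$ where a given entry $\zeta_{ij}$ vanishes, $\delta\leq r-2$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The points of $\Phi(\zeta)$ are the pairs $(h_1x^0,h_2\xi^0)$, where $h=h_1h_2$ and $\deg h_1=1-e_1$. Now apply (C1).

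(2) For $0\leq e\leq d$, let $Y_e\subset\cY$ be the locus of matrices $(x_i\xi_j)$ with $x_i\in H^0(\cO(e))$ and $\xi_j\in H^0(\cO(d-e))$. A point of $\cY$ lies in $Y_e$ if and only if $e_1\leq e\leq d-e_2$. Hence $Y^\circ=\cY\setminus\bigcup_{e\neq1}Y_e$. For $0<e<d$, the set $Y_e$ is compact by the argument given for $Y$, with $H_e$ in place of $H$. The set $Y_0$ is a continuous image of the product of $\Lk(k[[F^b]])$ with the compact set of primitive vectors of $\cO_F^a$. The case of $Y_d$ is symmetric.

(3) Suppose $\zeta$ is obtained by multiplication from points of universal covers which have $m$ coordinates in total. Then $\zeta$ is defined over the completed algebraic closure of the field generated over $k$ by these coordinates. Abhyankar's inequality gives $\delta\leq m-1$. In general $m=r$. If $x_i=0$ or $\xi_j=0$, we can take $m\leq r-1$.

Over $Y\setminus Y^\circ$, either the $x_i$ or the $\xi_j$ have a common zero. In the first case $x\in F^a\cdot x_0$ with $x_0\in H^0(\cO(1))$, so $m=r-a+1$. In the second case $\xi=h\xi'$ with $h\in H^0(\cO(1))$ and $\xi'\in H^0(\cO(d-2))^b$. Then $m=a+1+b(d-2)=r-b+1$; for $d=2$ the vector $\xi'$ lies in $F^b$ and needs no coordinate.
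\end{proof}

Let $\cG_t=f_!(\cF_t|_\Omega)$, where $\cF_t$ is now the sheaf on $\Lk(R')$. It is a sheaf of $R$-modules on $Y$, with a smooth action of $\cO_F^\times$. Put $\cG=\cG_\infty$ and $\cH=(f_*\cF)^\Gamma$. Let $\cH_t\subset\cH$ be the subsheaf of sections of valuation $>-t$, where valuations are normalised on $R$. Pullback of functions gives maps $\cF_t\to\cH_t$ of sheaves on $\Lk(R)$.

\begin{lemm}\label{lemm:stalks}
The stalks of $\cG_t$ are acyclic for every open subgroup of $\cO_F^\times$. Summation over $\varpi^\Z$ identifies $\cH$ with $\cG^{\cO_F^\times}/(\varpi-1)$. The map $\cF_t\to\cH_t$ is an isomorphism at the points of $Y^\circ$.
\end{lemm}

\begin{proof}
Let $v\in Y$ and let $C$ be a completed algebraic closure of the perfect field $k(v)$. By Lemma \ref{lemm:geom}(1), the fibre $f^{-1}(v)$ is a finite union of $\Gamma$-orbits, and for $w$ in this fibre $k(w)$ embeds in $C$ over $k(v)$. By the Ax--Sen--Tate theorem \cite{Ax}, $k(w)$ is the completion of an algebraic extension $k'$ of $k(v)$.

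The stabiliser $\Gamma_w\subset\cO_F^\times$ of $w$ acts faithfully on $k'$, because $\Gamma$ acts freely on $\Phi(\zeta)$. So it is the Galois group of $k'$ over the perfect field $k''=(k')^{\Gamma_w}$. If $v\in Y^\circ$, every automorphism of $C$ over $k(v)$ moves the point $(x,\xi)$ by an element of $\Gamma_w$. In that case $k''=k(v)$.

In a finite Galois extension of perfect valued fields of this kind, there are integral elements whose trace has arbitrarily small valuation: take $p$-power roots of an integral element with nonzero trace. These traces kill the higher Galois cohomology of any fractional ideal. So the ideals $\{v>-t\}$ and $\{v>0\}$ have no higher cohomology. Hence the stalk $\cF_{t,w}$ is acyclic for all open subgroups of $\Gamma_w$, and its $\Gamma_w$-invariants are the corresponding subquotient of $k''$.

The stalk of $\cG_t$ at $v$ is the space of compactly supported sections of $\cF_t$ on $f^{-1}(v)$, so the first assertion follows from Shapiro's lemma. Since $\Omega/\varpi^\Z$ is compact, the stalk of $\cH$ at $v$ is $\bigoplus k''/(k'')^{\circ\circ}$, with one summand for each $\Gamma$-orbit. The same is true of $\cG^{\cO_F^\times}/(\varpi-1)$. The other two assertions follow.
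\end{proof}

Call an $R$-module \emph{negligible} if $\m$ kills it, that is, if $N$ acts trivially. Since $\m^2=\m$, negligible modules form a Serre subcategory, which is stable under colimits.

\begin{prop}\label{prop:acyclic}
Let $a,b\geq1$ and $t\in(0,\infty]$, and let $\Gamma'\subset\cO_F^\times$ be an open subgroup. Then $H^i(\Gamma',S_{<t})$ is negligible for $i>0$. The natural map $H^{r-1}(Y,\cG_t^{\Gamma'})\to S_{<t}^{\Gamma'}$ has negligible kernel and cokernel.
\end{prop}

\begin{proof}
The fibres of $f$ are locally profinite, so $H^j(Y,\cG_t)=H^j_c(\Omega,\cF_t)$. The stalks of $\cF_t$ outside $\Omega$ are negligible. By Lemma \ref{lemm:cech}, modulo negligible modules, $H^j(Y,\cG_t)$ is $S_{<t}$ for $j=r-1$ and zero otherwise. By Lemma \ref{lemm:stalks}, the complex of locally constant cochains of $\Gamma'$ with values in $\cG_t$ is a resolution of $\cG_t^{\Gamma'}$. As $Y$ is compact, this gives a spectral sequence
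\[
H^i(\Gamma',H^j(Y,\cG_t))\Longrightarrow H^{i+j}(Y,\cG_t^{\Gamma'}).
\]
It degenerates modulo negligible modules. Its abutment vanishes in degrees $>r-1$, by Lemmas \ref{lemm:cd} and \ref{lemm:geom}(3).
\end{proof}

Put $\Theta^\sharp=H^{r-1}(Y,\cH)$. The functor $H^{r-1}(Y,-)$ is right exact, so $\Theta^\sharp=H^{r-1}(Y,\cG^{\cO_F^\times})/(\varpi-1)$. Proposition \ref{prop:acyclic} therefore gives an $R[z^{\pm1}]$-linear map
\[
\theta:\Theta^\sharp\longrightarrow\Theta
\]
with negligible kernel and cokernel.

\emph{We assume from now on that $a,b\geq3$.} Then $\Theta^\sharp$ is an $\Rb$-module. By Lemmas \ref{lemm:cd} and \ref{lemm:geom}(3), the closed set $Y\setminus Y^\circ$ has cohomological dimension at most $r-3$. With Lemmas \ref{lemm:geom}(2) and \ref{lemm:stalks}, this shows that the composite
\begin{equation}\label{eq:retract}
H_c^{r-1}(Y^\circ,\cF_t)\longrightarrow H^{r-1}(\cY,\cF_t)\longrightarrow H^{r-1}(Y,\cH_t)
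\end{equation}
is an isomorphism for every $t\in(0,\infty]$.

\subsection{Supersingularity}

For a subgroup $U\subset G$ and a representation $\pi$, let $\pi(U)$ be the span of the vectors $uw-w$, for $u\in U$ and $w\in\pi$. Let $\Theta_1$ be the image of $\theta$.

\begin{prop}\label{prop:theta1}
We have $\Theta_1=\Theta(\SL_n(F))\neq0$, and $\Theta_1(U_{ij})=\Theta_1$ for all $i\neq j$. Every irreducible quotient of $\Theta_1$ is supersingular.
\end{prop}

\begin{proof}
Let $U\subset N$ be a root subgroup, and let $u_1,\dots,u_d$ be a basis of a lattice in $U$. The map $(u_h-1)_h:\cH^d\to\cH$ is surjective at every point where the corresponding entry of $\zeta$ is nonzero. By Lemmas \ref{lemm:cd} and \ref{lemm:geom}(3), it is surjective on $H^{r-1}$. So $\Theta_1=\Theta_1(U)\subset\Theta(U)$. On the other hand $\Theta(N)\subset\Theta_1$, since the cokernel of $\theta$ is negligible. Hence $\Theta(U)=\Theta_1$ for every root subgroup $U\subset N$.

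Conjugating by permutation matrices, we get $\Theta(U_{ij})=\Theta(U_{il})=\Theta(U_{lj})$ for distinct $i,j,l$. So all the spaces $\Theta(U_{ij})$ are equal to $\Theta_1$. It follows that $\Theta_1=\Theta(\SL_n(F))$. This is a subrepresentation, so $\Theta_1(U_{ij})=\Theta_1$ for all $i\neq j$ by conjugation.

Suppose $\Theta_1=0$, so that $\Theta$ is negligible. Let $S_0\subset S$ be the subspace fixed by the Teichm\"uller representatives in $\Gamma$. It is spanned by a nonempty set of monomials $x^{-\alpha}$. Put $\Gamma_1=1+\varpi\cO_F$. The $\Gamma_1$-invariants of $S_0/(\varpi-1)S_0$ are an extension of a submodule of $H^1(\Gamma_1,S)$ by $\Theta$, so they are negligible. As $\Gamma_1$ is pro-$p$, the socle filtration shows that $S_0/(\varpi-1)S_0$ is negligible. So $\SL_n(F)$ acts trivially on it. This is absurd, because $\mathrm{diag}(\varpi,\varpi^{-1},1,\dots,1)$ moves each monomial to a different $\varpi^\Z$-orbit.

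Let $\pi$ be an irreducible quotient of $\Theta_1$. It is admissible, it is killed by $I$, and it has no nonzero linear form invariant under a root subgroup. By \cite[Thm.~1.1]{He}, $\pi$ is supersingular, or is induced from a proper parabolic subgroup, or is a twist of a generalised Steinberg representation
\[
\mathrm{Sp}_Q=C^\infty(G/Q)\Big/\sum_{Q'\supsetneq Q}C^\infty(G/Q').
\]
In the induced case, evaluation at $1$ gives a linear form invariant under a root subgroup, which is impossible.

Suppose $Q$ is standard and is not the Borel subgroup. Let $Q^*\neq G$ be the standard parabolic subgroup attached to the complementary set of simple roots, and $W^*$ its Weyl group. The alternating sum of the evaluations at the points $wQ$, for $w\in W^*$, is a nonzero linear form on $\mathrm{Sp}_Q$. It is invariant under the unipotent radical of $Q^*$, so this case is impossible too.

Finally, the Steinberg representation restricts to the regular representation $C_c^\infty$ of a maximal unipotent subgroup. So it is a faithful $R$-module, whereas $I\neq0$ by Proposition \ref{prop:closed}. Therefore $\pi$ is supersingular.
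\end{proof}

\subsection{Proof of the theorem}

Let $J\subset L$ be the subgroup generated by $\SL_2(F)$, acting on the coordinates $1,2$, and by the diagonal matrices whose entries in positions $1,2,a+1,a+2$ are equal. It fixes the minor $\zeta_{11}\zeta_{22}-\zeta_{12}\zeta_{21}$. Let $\Theta_{1,t}$ be the image of $H^{r-1}(Y,\cH_t)$ in $\Theta_1$.

\begin{prop}\label{prop:horo}
For some $t<\infty$ we have $\Theta_1=k[J]\,\Theta_{1,t}$.
\end{prop}

\begin{proof}
Write $S=S'\otimes S''$, where $S'$ involves the variables $x_1,x_2,\xi_1,\xi_2$ and $S''$ involves the others. Let $J'\subset J$ be the subgroup acting only on the first set of variables. Its scalar elements can make the pole order in $(\xi_1,\xi_2)$ of any given vector as small as we wish. So Lemma \ref{lemm:gap} gives a surjective $\cO_F^\times$-equivariant map $\bigoplus_{g\in J'}S'_{<1}\to S'$. Let $M$ be its kernel.

Let $N''=\mathrm M_{(a-2)\times(b-2)}(F)\subset N$ be the block which acts on $S''$. By Proposition \ref{prop:acyclic} for the pair $(a-2,b-2)$, this group acts trivially on $H^1(\Gamma_1,S'')$. Since $M$ is a union of successive extensions of trivial representations of $\Gamma_1$, it also acts trivially on $H^1(\Gamma_1,M\otimes S'')$. As $\cO_F^\times/\Gamma_1$ has order prime to $p$, we deduce
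\[
S^{\cO_F^\times}(N'')\subset k[J']\,(S'_{<1}\otimes S'')^{\cO_F^\times}\subset k[J]\,S_{<2}^{\cO_F^\times}.
\]
For the second inclusion, any vector of $S''$ is moved into $S''_{<1}$ by a diagonal element of $J$ which does not act on $S'$.

Multiply by $\m$ and project to $\Theta$. By Proposition \ref{prop:theta1}, the left side becomes $\Theta_1$. By Proposition \ref{prop:acyclic}, $\m S_{<2}^{\cO_F^\times}$ lies in the image of $H^{r-1}(Y,\cG_2^{\cO_F^\times})$. The valuations of the $\mu(X_i)$ have a positive lower bound on $\Lk(R')$, so the map $\cG_2^{\cO_F^\times}\to\cH$ takes values in $\cH_t$ for some finite $t$.
\end{proof}

\begin{theo}\label{theo:main}
Let $F\neq\Qp$ and $n=a+b$ with $a,b\geq3$. The representation $\Theta_1$ is nonzero, admissible, of finite length and of finite presentation. Each of its irreducible quotients is admissible, supersingular and of finite presentation.
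\end{theo}

\begin{proof}
By Propositions \ref{prop:adm}, \ref{prop:length} and \ref{prop:theta1}, it suffices to show that $\Theta_1$ is of finite presentation. Indeed, the kernel of a map onto an irreducible quotient has finite length, so it is finitely generated.

Since $H^j(Y,\cH)=0$ for $j>r-1$, we have a $z$-equivariant morphism
\[
\psi:R\Gamma(\cY,\cF)\longrightarrow R\Gamma(Y,\cH)\longrightarrow\Theta^\sharp[1-r]\xrightarrow{\ \theta\ }\Theta_1[1-r].
\]
Take $t$ as in Proposition \ref{prop:horo}. By \eqref{eq:retract} and Proposition \ref{prop:lift}(1), there is a finite-dimensional $KZ$-stable subspace $V\subset\Theta_1$ with $\Theta_{1,t}\subset RV$. As $z\Theta_{1,t}=\Theta_{1,pt}$, we have $\Theta_1=R[z^{\pm1}]V$. Proposition \ref{prop:horo} also gives
\[
\Theta_1=z^{-1}\Theta_1=R\cdot k[J]\,z^{-1}V.
\]

Write $\Theta_1$ as the filtered colimit of the quotients $\Pi_i$ of $\ind_{KZ}^GV$ by the finitely generated subrepresentations of the kernel of $\ind_{KZ}^GV\to\Theta_1$. Choose a finite set $\Sigma=\Sigma^{-1}$ which generates $L$ together with $L\cap K$. The inclusions
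\[
V\subset R\cdot k[J]\,z^{-1}V,\qquad gV\subset R[z^{\pm1}]V\quad(g\in\Sigma)
\]
hold in $\Theta_1$ and amount to finitely many relations. So they hold in $\Pi_i$ for large $i$. The second inclusion shows that $R[z^{\pm1}]V$ is stable under $P$. Since $G=PK$, we get $\Pi_i=R[z^{\pm1}]V$. By Proposition \ref{prop:propag}, the first inclusion then gives $I\Pi_i=0$.

Thus $\Theta_1$ is a filtered colimit of the $\Rb[z^{\pm1}]$-modules $\Pi_i$. By Proposition \ref{prop:lift}(2), the map $H^{r-1}(\psi)$ lifts to some $\Pi_i$. Composing this lift with the section $\Theta^\sharp\to H^{r-1}(\cY,\cF)$ provided by \eqref{eq:retract}, we obtain an $R[z^{\pm1}]$-linear map
\[
\sigma:\Theta^\sharp\longrightarrow\Pi_i
\]
which lifts $\theta$. After increasing $i$, its image contains $V$, so $\sigma$ is surjective.

The kernel $W$ of $\Pi_i\to\Theta_1$ is therefore $\sigma(\ker\theta)$, which is negligible. So $W$ is a representation of $G$ on which $N$, and hence $\SL_n(F)$, acts trivially. By Lemma \ref{lemm:kernel} it is finite-dimensional. We conclude that $\Theta_1=\Pi_i/W$ is of finite presentation.
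\end{proof}

\begin{rema}
Let $\pi$ be an irreducible quotient of $\Theta_1$. A finite presentation of $\pi$ involves only finitely many coefficients, so $\pi$ is defined over a finite field. Moreover, in the category of representations with the central character of $\pi$, the space $\Ext^1_G(\pi,\pi')$ is finite-dimensional for every admissible $\pi'$. Indeed, if $\pi=\ind_{KZ}^GV/W$ with $W$ finitely generated, it sits in an exact sequence between the finite-dimensional spaces $\mathrm{Hom}_G(W,\pi')$ and $\Ext^1_{KZ}(V,\pi')$.
\end{rema}

\end{document}
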